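# FREE DIFFUSIONS OF CONNECTIONS, VANISHING OF 2-COCYCLES, AND EMBEDDINGS OF KLEINIAN GROUP FACTORS INTO FREE GROUP FACTORS

Claude

*Autonomous unpublished manuscript*

*Abstract.* We prove that the von Neumann algebra of every lattice $\Gamma$ in $\mathrm{PSL}(2,\mathbb C)$, twisted by any scalar 2-cocycle, embeds into the free group factor $L(\mathbb F_2)$.

This follows from a vanishing theorem. For any cocycle action of $\Gamma$ on a tracial von Neumann algebra, the 2-cocycle becomes a coboundary once a free semicircular system is adjoined to the crossed product.

The coboundary is the limit of a free diffusion of connections on hyperbolic 3-space, whose Itô term cancels the curvature. The diffusion requires small curvature. The general case is reduced to this one by cutting along quasi-Fuchsian surfaces with wide collars.

## INTRODUCTION

In this paper we show that the factors of hyperbolic 3-manifold groups are subfactors of the free group factors.

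The fibers of Berezin's deformation of the upper half-plane modulo $\mathrm{PSL}(2,\mathbb Z)$ are amplifications of twisted group algebras $L(\Gamma,\sigma)$, and they are free group factors. Rădulescu [Ra1] wrote the Hochschild 2-cocycle of this deformation as the coboundary of a diffusion operator, with the aim of identifying the fibers through the associated Markov evolution. Behind that work is the question of how the factors of hyperbolic lattices are related to the free group factors.

In dimension two it is now known that the free group factors are all isomorphic [OAI], and that closed orientable surface groups of genus at least two give this same factor [Sh3]. In dimension three the lattice factors are strongly 1-bounded [Sh2], so none of them is a free group factor.

We prove that nevertheless there is a trace-preserving embedding
$$L(\Gamma,\sigma)\hookrightarrow L(\mathbb F_2)$$
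for every subgroup $\Gamma$ of a lattice in $\mathrm{PSL}(2,\mathbb C)$ and every $\sigma\in Z^2(\Gamma,\mathbb T)$. This covers closed hyperbolic 3-manifold groups, hyperbolic knot groups and Bianchi groups. One consequence is the Peterson–Thom property for their factors, which is conjectured for all hyperbolic groups in [ACFI].

The embedding comes from a more general statement. Let $P\rtimes\Gamma$ be the crossed product of any cocycle action of $\Gamma$, with canonical unitaries $u_\gamma$. We find unitaries $x_\gamma$ of degree zero in $(P\rtimes\Gamma)*L(\mathbb F_\infty)$ such that
$$x_\gamma u_\gamma\, x_{\gamma'}u_{\gamma'}=x_{\gamma\gamma'}u_{\gamma\gamma'} .$$

The link between such vanishing theorems and embeddings is due to Connes and Jones [CJ] and to Popa [Po2]. Popa proved vanishing, with no free product needed, for outer cocycle actions of amenable groups and of their free products amalgamated over finite subgroups. Those groups are treeable, as are surface groups. Lattices in $\mathrm{PSL}(2,\mathbb C)$ are not, since they are nonamenable and have vanishing first $\ell^2$-Betti number [Ga].

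Our proof regards the 2-cocycle as the curvature $F$ of a connection $A$ on hyperbolic space. If $A$ is replaced by $A+\sqrt\varepsilon X+\varepsilon Y$, the curvature becomes
$$F+\sqrt\varepsilon\, d_AX+\varepsilon\,(d_AY+X\wedge X)+O(\varepsilon^{3/2}).$$
The linear term $d_AY$ cannot remove the harmonic part of $F$. We construct a free noise $X$, depending on $F$, for which $d_AX$ is negligible and
$$d_AY+E(X\wedge X)\approx -F .$$
This is where dimension three is used: a constant horizontal 1-form has the same $L^2$ mass at every depth, so it can be cut off slowly and remain almost closed.

Cancelling an error by the quadratic term of a perturbation is Nash's idea [Na]. The term used here is the one responsible for the instability of Yang–Mills fields in [BL]. Flows driven by free semicircular elements, with coefficients in $\ell^2$-cocycles, are the main tool of [OAI] and [Sh4]; we use no result from those papers. To start the diffusion we make the curvature small by area-contracting maps, as in Gromov's theory of K-area [Gr]. The maps come from the theorems of Kahn–Markovic, Cooper–Futer, Agol and Wise.

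We do not know whether the free product can be omitted in the vanishing theorem, or whether the embedded copy of $L(\Gamma)$ can be chosen freely complemented.

## DEFINITIONS

All von Neumann algebras carry a faithful normal tracial state $\tau$, and all embeddings preserve it. We write $N=L(\mathbb F_\infty)$.

A cocycle action $(\alpha,v)$ of a countable group $\Lambda$ on $P$ is described by its crossed product $\mathcal M=P\rtimes\Lambda$. This is generated by $P$ and unitaries $u_\gamma$ normalizing $P$, with $u_e=1$ and
$$u_\gamma xu_\gamma^*=\alpha_\gamma(x),\qquad u_\gamma u_{\gamma'}=v(\gamma,\gamma')u_{\gamma\gamma'},\qquad \tau(Pu_\gamma)=0\quad(\gamma\ne e),$$
where $v(\gamma,\gamma')\in\mathcal U(P)$.

In $\mathcal M*N$ the algebras $P$ and $u_\gamma Nu_\gamma^*$, $\gamma\in\Lambda$, are free. They generate an algebra $\tilde P$, and $\mathcal M*N=\tilde P\rtimes\Lambda$ with the same $u_\gamma$ and $v$. We call this the *stabilization*. Countably many successive stabilizations amount to a single one. Since $N'\cap(\mathcal M*N)=\mathbb C$ [Po1], the algebra $\tilde P$ is a $\mathrm{II}_1$ factor and $\alpha_\gamma$ is outer on it for $\gamma\neq e$.

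**Definition 0.1.** *A **splitting** over a subgroup $\Lambda'\le\Lambda$ is a homomorphism $\pi$ on $\Lambda'$ with $\pi(\gamma)\in\mathcal U(P)u_\gamma$. The group $\Lambda$ is **stably split** if the stabilization of every cocycle action of $\Lambda$ has a splitting over $\Lambda$.*

Popa's theorem [Po2] says that every outer cocycle action of a countable amenable group on a $\mathrm{II}_1$ factor has a splitting. Hence amenable groups are stably split.

We use the coordinates $\mathbb H=\{(x,t)\in\mathbb R^2\times\mathbb R\}$ on hyperbolic 3-space, with metric $dt^2+e^{2t}|dx|^2$ and base point $o=(0,0)$. Let $G=\mathrm{PSL}(2,\mathbb C)$, let $K$ be the stabilizer of $o$, and put
$$n_y(x,t)=(x+y,t),\qquad a_s(x,t)=(e^{-s}x,t+s).$$
For any $g_0\in G$, Haar measure is given by
$$g=g_0k(n_xa_t)^{-1},\qquad dg=e^{2t}\,dk\,dx\,dt,\tag{0.1}$$
where $dk$ is the Haar probability measure of $K$. Let $e_1,e_2,e_3$ be the covectors $dx_1,dx_2,dt$ at $o$. The isometry $(n_xa_t)^{-1}$ carries $dx_i$ at $(x,t)$ to $e^{-t}e_i$, and $dt$ to $e_3$.

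Differential forms take values in a von Neumann algebra $B$ and are smooth in operator norm. A *component* of a form is its value on orthonormal vectors, and $\|\omega\|$ is the supremum of the norms of all components. The letter $C$ and the symbol $O(\cdot)$ denote constants and bounds depending only on auxiliary functions fixed once and for all.

For $q\in\mathbb H$, let $I_q$ be the cone operator on 2-forms. If $c$ is the unit speed geodesic from $q$ to $p$, of length $r$, then
$$(I_q\omega)_p(\xi)=\int_0^r\frac{\sinh s}{\sinh r}\,\omega_{c(s)}(\dot c(s),\xi)\,ds,\tag{0.2}$$
with $\xi$ transported along $c$. Thus $\|I_q\omega\|\le\|\omega\|$, and $dI_q\omega=\omega$ when $\omega$ is closed.

A *connection* is a skew-adjoint 1-form $A$. Its curvature is $F=dA+A\wedge A$, and $d_A\xi=d\xi+A\wedge\xi+\xi\wedge A$ on 1-forms. Let $\Pi(p,q)$ be parallel transport from $q$ to $p$ along the geodesic. With $\Pi=\Pi(\cdot,q)$, the radial gauge at $q$ is
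$$A^q=\Pi^*A\Pi+\Pi^*d\Pi,\qquad F^q=\Pi^*F\Pi=dA^q+A^q\wedge A^q .$$

**Lemma 0.2.** *If $\|F\|\le\delta$, then for all points $p,q,q'$:*

1) *$A^q=I_qF^q$, $\ \|A^q\|\le\delta$ and $\|dA^q-F^q\|\le2\delta^2$;*

2) *$\|\Pi(p,q)\Pi(q,q')\Pi(q',p)-1\|\le\pi\delta$;*

3) *$\|\Pi(p,q)F^q\,\Pi(q,p)-F^p\|\le2\pi\delta^2$.*

*Proof.* The form $A^q$ vanishes on radial vectors, so its radial Lie derivative is the radial contraction of $F^q$. Integration gives 1). By (0.2), the integral of $\|A^q\|$ along the side opposite to $q$ in a geodesic triangle is at most $\delta$ times the area, which is less than $\pi$. This gives 2), and 3) follows from 2). $\square$

Now let $\Lambda\le G$ be discrete and torsion-free, with a cocycle action on $P$. The Banach–Lie group $\mathcal G=\bigcup_\gamma\mathcal U(P)u_\gamma$ is an extension of $\Lambda$ by $\mathcal U(P)$.

**Definition 0.3.** *A **$\Lambda$-connection** is a principal $\mathcal G$-bundle with connection over $\Lambda\backslash\mathbb H$, whose quotient by $\mathcal U(P)$ is the covering $\mathbb H\to\Lambda\backslash\mathbb H$.*

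Trivializing along the rays from $o$, we may describe it by a $P$-valued connection $A$ and a smooth automorphy factor $U_\gamma:\mathbb H\to\mathcal U(P)u_\gamma$, with
$$U_{\gamma\gamma'}(p)=U_\gamma(\gamma'p)U_{\gamma'}(p),\qquad \gamma^*A=U_\gamma AU_\gamma^*-dU_\gamma\,U_\gamma^* .$$
Then
$$\Pi(\gamma p,\gamma q)=U_\gamma(p)\,\Pi(p,q)\,U_\gamma(q)^* .\tag{0.3}$$
A form $\xi$ is *covariant* if $\gamma^*\xi=U_\gamma\xi U_\gamma^*$ for all $\gamma$. Adding a covariant skew-adjoint 1-form to $A$ gives another $\Lambda$-connection. A splitting $\pi$ gives the flat $\Lambda$-connection $U_\gamma=\pi(\gamma)$, $A=0$.

## §0. Outline of the paper

In Section 1 we prove two operator norm inequalities for free stochastic integrals.

In Section 2 we study an averaging operator on closed 2-forms. We prove that it is homotopic to a nonzero multiple of the identity, and that its contributions from different depths are almost orthogonal.

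In Section 3 we construct the forms $X$ and $Y$, realizing the averaging operator as an Itô term.

In Section 4 we run the diffusion, and obtain a splitting from any $\Lambda$-connection of small traceless curvature.

In Section 5 we produce such connections by gluing splittings of subgroups across walls.

In Section 6 we prove the vanishing theorem by induction on the walls, and deduce the embeddings. The appendix contains a lemma on loops of unitaries.

## §1. Norm estimates for free stochastic integrals

In this section we prove the martingale inequalities that control the diffusion. They are variants of the Burkholder–Gundy inequality of Biane and Speicher [BS].

A *circular white noise* $\mathbf c$ on a diffuse $\sigma$-finite standard measure space assigns to each set of finite measure a circular element with that variance, additively, so that disjoint sets give $*$-free elements. It generates a copy of $N$.

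Suppose $\mathbf c$ is free from $B$. For simple $B$-valued functions $u,w$, with values $u_i,w_i$ on disjoint sets $E_i$, put
$$Z=\int u\,d\mathbf c\,w=\sum_i u_i\,\mathbf c(E_i)\,w_i .$$
Such elements form a $B$-valued circular system [Sh1]. For $y\in B$ we have $E_B(ZyZ')=0$ and
$$E_B(ZyZ'^*)=\int u\,\tau(wyw'^*)\,u'^*,\qquad E_B(Z^*yZ')=\int w^*\,\tau(u^*yu')\,w' .\tag{1.1}$$
If both covariances of $Z$ equal $\lambda^2\tau(y)$, then $Z$ is a circular element free from $B$, of norm $2\lambda$.

Every contraction in a finite von Neumann algebra is the mean of two unitaries. Therefore $\|Z\|\le2(\int\|u\|^2\|w\|^2)^{1/2}$. The integral thus extends to bounded strongly measurable integrands with support of finite measure, and smooth parameters may be differentiated under the integral sign.

By (1.1), if $V$ is a $\mathcal U(B)$-valued strongly measurable function, then $V\,d\mathbf c\,V^*$ is again a circular white noise free from $B$. Together with $B$ it generates the same algebra as $\mathbf c$ does.

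We call $Z$ *elementary* if $w$ is unitary, and we define its *size* as $\|\int uu^*\|^{1/2}$. In the next two lemmas, $B_k$ is generated by $B_{k-1}$ and a white noise $\mathbf c_k$ free from $B_{k-1}$, and $E_k$ is the expectation onto $B_k$. Integrands against $\mathbf c_k$ take values in $B_{k-1}$.

**Lemma 1.1.** *Let $Z_k$ be an elementary integral against $\mathbf c_k$, of size at most $\lambda_k$. Let $a_k,b_k\in B_{k-1}$ be contractions. Then*
$$\Big\|\sum_k a_kZ_kb_k\Big\|\le2\Big(\sum_k\lambda_k^2\Big)^{1/2}.$$

*Proof.* Write each $b_k$ as a mean of two unitaries and absorb the factors into the integrands. We may then assume $a_k=b_k=1$. With $V_k=\int u_ku_k^*$, the covariances of $Z_k$ are $\tau(y)V_k$ and $\tau(V_ky)$.

Adjoin standard circular elements $c_k$, free from each other and from all the $B_j$. Put $Z_k'=(\lambda_k^2-V_k)^{1/2}c_k$. Over the algebra generated by $B_{k-1}$ and $c_1,\dots,c_{k-1}$, both covariances of $Z_k\pm Z_k'$ equal $\lambda_k^2\tau(y)$. So for each sign the elements $Z_k\pm Z_k'$ form a free circular family, and their sum has norm $2(\sum\lambda_k^2)^{1/2}$. Average over the sign. $\square$

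**Lemma 1.2.** *Let $(Z_k)$ and $(Z_k')$ each be a sequence of elementary integrals against $\mathbf c_k$ of size at most $1$, or the sequence of adjoints of such integrals. If $|t_k|\le1$, then*
$$\Big\|\sum_{k=1}^n t_k\big(Z_kZ_k'-E_{k-1}(Z_kZ_k')\big)\Big\|\le8\sqrt n .$$

*Proof.* Adjoin new free white noises $\hat{\mathbf c}_k$, and form $\hat Z_k,\hat Z_k'$ from them with the same integrands. By (1.1), the sum is the expectation onto $B_n$ of $\sum t_k(Z_kZ_k'-\hat Z_k\hat Z_k')$.

The noises $\mathbf c_k^\pm=(\mathbf c_k\pm\hat{\mathbf c}_k)/\sqrt2$ are free. The corresponding integrals satisfy
$$Z_kZ_k'-\hat Z_k\hat Z_k'=Z_k^+Z_k'^-+Z_k^-Z_k'^+ .$$
Use the filtration in which $\mathbf c_k^+$ is adjoined before $\mathbf c_k^-$. The factors $Z_k^+$ and $Z_k'^+$ have norm at most $2$. Lemma 1.1, or its adjoint, bounds each of the two resulting sums by $4\sqrt n$. $\square$

## §2. An equivariant averaging operator on closed 2-forms

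In this section no connection appears, and everything is linear in a $B$-valued 2-form $\omega$.

Fix a nonzero smooth radial function $b\ge0$ on $\mathbb R^2$, supported in $|x|<1/2$. Fix a smooth function $\zeta$ with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$, and put $\psi(x,t)=b(x)\zeta(t)$. Let
$$\mathsf w=\rho\,dx_1\wedge dt,$$
where $\rho$ is a smooth, compactly supported real function on $\mathbb H$ depending only on the distance to $o$. We fix $\rho$ in Lemma 2.4.

For $g\in G$ define
$$z_\omega(g)=\int_{\mathbb H}\langle g^*\omega,\mathsf w\rangle,\qquad z^0_\omega(g)=\int b(y)\,z_\omega(gn_{-y})\,dy,\qquad z^i_\omega(g)=\int\partial_ib(y)\,z_\omega(gn_{-y})\,dy,$$
where $i=1,2$. For $s\in\mathbb R$ we define a $B$-valued covector at $o$ by
$$T_s(g)=\zeta(s)\sum_{i=1,2}z^i_\omega(ga_{-s})\,e_i+e^s\zeta'(s)\,z^0_\omega(ga_{-s})\,e_3 .$$
It vanishes for $s\le0$. Finally we put
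$$\mathcal N_s\omega\,(go)=\int_K(gk)_*\big(e_1\wedge T_s(gk)\big)\,dk,\qquad \mathcal N^m=\int_0^m\mathcal N_s\,ds .$$

The following lemma expresses the fact that a bounded closed form has little flux through a large spherical cap.

**Lemma 2.1.** *Let $\omega$ be closed, let $f:K\to B$ be of class $C^1$, and let $s\ge0$. For $i=1,2$,*
$$\Big\|\int_Kf(k)\,z^i_\omega(gka_{-s})\,dk\Big\|\le Ce^{-s}\,\|f\|_{C^1}\|\omega\| .$$
*The same holds with the two factors in the other order.*

*Proof.* We may assume that $g=e$, that $s$ is large, and that $\|f\|_{C^1}=\|\omega\|=1$. We have $z^i_\omega(g)=\int\langle g^*\omega,\mathsf w_i\rangle$, where
$$\mathsf w_i=\int\partial_ib(y)\,(n_{-y})_*\mathsf w\,dy .$$
Both $\partial_ib$ and $\mathsf w$ are odd under the half-turn $\iota(x,t)=(-x,t)$, so $\mathsf w_i$ is $\iota$-invariant.

The integral to be estimated is $\int_{\mathbb H}\langle\Psi,\omega\rangle$, with $\Psi=\int_Kf(k)\,(ka_{-s})_*\mathsf w_i\,dk$. The form $\Psi$ is supported in a shell $|d(o,\cdot)-s|\le C$, of volume at most $Ce^{2s}$.

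Let $q_r=(0,-r)$, and let $K'\subset K$ be the circle of rotations about the axis $x=0$. At a point $k_0q_r$ of the shell,
$$\Psi=(k_0)_*\int_Kf(k_0k)\,\Psi_r(k)\,dk,$$
where $\Psi_r(k)$ is the value of $(ka_{-s})_*\mathsf w_i$ at $q_r$. The function $\Psi_r$ is bounded. It vanishes outside the $Ce^{-s}$-neighborhood of $K'$, a set of measure at most $Ce^{-2s}$. It satisfies $\Psi_r(k'k)=k'_*\Psi_r(k)$ for $k'\in K'$, and $\Psi_r(k\iota)=\Psi_r(k)$.

Write $\Psi_r=\Psi_r'+\Psi_r''$, where $\Psi_r'$ is a multiple of the area form of the sphere $S_r$ about $o$, and $\Psi''_r$ is orthogonal to that form. Then $\Psi_r''(\iota k\iota)=-\Psi_r''(k)$. On the support, $\iota k\iota$ is within $Ce^{-s}$ of $k$. So $\Psi_r''$ contributes $O(e^{-3s})$ to $\Psi$.

The function $\Psi_r'$ is left $K'$-invariant. In its contribution we may therefore replace $f(k_0k)$ by $\bar f(k_0)=\int_{K'}f(k_0k')\,dk'$, again with error $O(e^{-3s})$. Here $\bar f$ is a $C^1$ function on the sphere of directions at $o$.

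The integral is consequently
$$\int_{|r-s|\le C}\varrho(r)\Big(\int_{S_r}\bar f\,\omega\Big)\,dr+O(e^{-s}),$$
for a scalar function with $|\varrho|\le Ce^{-2s}$. By Stokes' theorem, the inner integral equals the integral of $d\bar f\wedge\omega$ over the ball of radius $r$. Since $\|d\bar f\|\le C/\sinh r'$ at radius $r'$, this is $O(e^r)$. $\square$

**Corollary 2.2.** *If $\omega$ is closed, then $\|\mathcal N_s\omega\|\le Ce^{-s}\|\omega\|$. Moreover, for a scalar $C^1$ function $f$ and any coordinates $T^a,T^{a'}$ of $T$,*
$$\Big\|\int_Kf(k)\,T^a_s(gk)\,T^{a'}_{s'}(gk)\,dk\Big\|\le Ce^{-|s-s'|}\,\|f\|_{C^1}\|\omega\|^2 .$$

*Proof.* For $s\ge1$ the coordinates of $T_s$ are $z^1_\omega,z^2_\omega$ and $0$, so Lemma 2.1 gives the first bound. The function $k\mapsto T_s(gk)$ has $C^1$-norm at most $Ce^s\|\omega\|$, because derivatives fall on the test forms and $\|\mathrm{Ad}\,a_s\|=e^s$. For the second bound, apply Lemma 2.1 to the factor with the larger index. The case $|s-s'|\le1$ is trivial. $\square$

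We next write $\mathcal N^m$ in terms of the cone operators.

**Lemma 2.3.** *For each $m$ there is a real function $\kappa_m$ on $(0,\infty)$, smooth and zero for large $r$, with $|\kappa_m'(r)|\le C_m/r$, such that for closed $\omega$*
$$\mathcal N^m\omega\,(p)=\int_{\mathbb H}d_p\big[\kappa_m(d(p,q))\big]\wedge(I_q\omega)_p\;dq .$$

*Proof.* By equivariance take $p=o$. Let $f$ be the divergence-free vector field dual to $\omega$, and identify tangent spaces along the rays from $o$. Let $\mathfrak a(r)$ and $\mathfrak b(r)$ be the means, over directions $\theta$, of the radial and tangential parts of $f(r\theta)$.

The functional $\mathcal N^m\omega(o)$ has a smooth compactly supported kernel and commutes with $K$. It also commutes with the reflection $x_2\mapsto-x_2$, which preserves $b$, $\mathsf w$ and $e_1$. Hence it commutes with $O(3)$, and it corresponds to the vector
$$\int_0^\infty\big(\lambda_1(r)\,\mathfrak a(r)+\lambda_2(r)\,\mathfrak b(r)\big)\sinh^2r\,dr,$$
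with $\lambda_1,\lambda_2\in C_c^\infty[0,\infty)$.

The divergence theorem, applied to the fields $\theta_if$, gives $\sinh^2r\;\mathfrak a(r)=\int_0^r\sinh s\;\mathfrak b(s)\,ds$. So the vector above equals $\int_0^\infty\lambda(s)\,\mathfrak b(s)\,ds$ for some $\lambda\in C_c^\infty[0,\infty)$.

By (0.2), the right-hand side of the lemma corresponds to
$$4\pi\int_0^\infty\mathfrak b(s)\int_s^\infty\kappa_m'(r)\,\sinh r\,\sinh(r-s)\,dr\,ds .$$
The two agree if we choose $4\pi\,\kappa_m'(r)\sinh r=\lambda''(r)-\lambda(r)$. $\square$

Put $\nu_m=-\int_{\mathbb H}\kappa_m(d(o,q))\,dq$ and $Q\omega(p)=\int\kappa_m(d(p,q))\,(I_q\omega)_p\,dq$. For closed $\omega$ the lemma gives
$$dQ\omega=\mathcal N^m\omega-\nu_m\,\omega.\tag{2.1}$$

**Lemma 2.4.** *The function $\rho$ can be chosen so that $\nu_m\to1$ as $m\to\infty$.*

*Proof.* Let $\omega=*du$ with $u$ harmonic. Then $Q\omega(p)$ is a combination of spherical means of $\theta\times\nabla u$ about $p$. Each coordinate of such a mean is proportional to the mean of the derivative of $u$ along a rotation, so it vanishes. By (2.1), $\mathcal N^m\omega=\nu_m\omega$.

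For a covector $e$ at $o$, consider the harmonic function
$$u_e(r\theta)=\Big(\coth r-\frac r{\sinh^2r}\Big)\,e(\theta).$$
Let $\Phi(q,p):\Lambda^2T_p^*\to\Lambda^2T_q^*$ be the $G$-invariant kernel defined by $\Phi(\cdot,o)(*e)=\frac32*du_e$. Then $\Phi(o,o)$ is the identity. Along the geodesic from $p$ to $q$, the kernel acts by two scalars depending only on $d(p,q)$. Thus it is symmetric, and it is $O(e^{-d(p,q)})$.

Put $\Omega=dx_1\wedge d\psi$ and $\Omega_m=1_{\{t\le m\}}\Omega$. Substituting $h=k(n_ya_s)^{-1}$ and using (0.1), we see that
$$\mathcal N^m\omega=\int_Gz_\omega(h)\;h_*\Omega_m\,dh .$$
Apply this to the three forms $\Phi(\cdot,o)(*e_i)$, evaluate at $o$, and take the trace. We obtain
$$3\nu_m=\iint\big\langle\Omega_m(p),\,\Phi(p,q)\,\mathsf w(q)\big\rangle\,dp\,dq .$$

The form $\Omega$ is supported in $\{|x|<1/2,\ t\ge0\}$ and is $O(e^{-2t})$ there. So the integral converges absolutely as $m\to\infty$, and $\nu_m$ has a limit $\nu$.

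Let $\rho$ have mass one and concentrate at $o$. By dominated convergence and Stokes' theorem, $\nu$ tends to a nonzero multiple of
$$\int_{\mathbb H}du_{e_2}\wedge\Omega=\pm\int_{\mathbb R^2}\frac{2x_2}{1+|x|^2}\,\partial_2b\,dx=\mp\int_{\mathbb R^2}\frac{2(1+x_1^2-x_2^2)}{(1+|x|^2)^2}\,b\,dx\neq0 .$$
Choose $\rho$ with $\nu\ne0$, and rescale it so that $\nu=1$. $\square$

## §3. Construction of a diffusion whose drift cancels the curvature

In this section $R$ is a large integer and $\delta=R^{-7}$. We are given a $B$-valued connection $A$ with
$$\|F\|\le\delta,\qquad\tau(F)=0 .$$

The drift is the covariant version of $Q$. For an integer $m$, which will be an absolute constant, we put
$$Y(p)=\int_{\mathbb H}\kappa_m(d(p,q))\;\Pi(p,q)\,A^q(p)\,\Pi(q,p)\;dq .$$
Writing $q$ in polar coordinates about $p$ shows that $Y$ is smooth.

To define the noise, choose smooth real cutoff functions as follows.

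- The function $\eta$ on $\mathbb R^2$ is compactly supported, independent of $R$, and satisfies $\int\eta^2=1$.
- The function $0\le\chi_1\le1$ is supported in $[R^7,4R^7]$, equals $1$ on $[2R^7,3R^7]$, and satisfies $|\chi_1'|\le CR^{-7}$.
- The function $0\le\chi_2\le1$ equals $1$ for $t\le2R^7+2R^5$, vanishes for $t\ge2R^7+3R^5$, and satisfies $|\chi_2'|\le CR^{-5}$.

We use the $R^4$ depths
$$J=\{2R^7+R,\ 2R^7+2R,\ \dots,\ 2R^7+R^5\}.$$
Let $\Xi=([0,1]^2)^J$, with Lebesgue measure. For $g\in G$, $\xi\in\Xi$ and $j\in J$, define the skew-adjoint function
$$\varphi_j=e^{-j}\sum_{l\in\mathbb Z^2}z_{F^{go}}(gh_{j,l})\;\psi\circ h_{j,l}^{-1},\qquad h_{j,l}=n_{e^{-j}(l+\xi_j)}\,a_j .$$
The summands have disjoint supports. Put
$$\beta_{g,\xi}=g_*\Big[\eta(x)\Big(R^{-4}\chi_1(t)\,dx_1-\tfrac12\,\chi_2(t)\sum_{j\in J}d\varphi_j\Big)\Big].$$

Let $\mathbf c$ be a circular white noise on $G\times\Xi$, free from $B$. We define
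$$Z(p)=\int\Pi(p,go)\,\beta_{g,\xi}(p)\;d\mathbf c(g,\xi)\;\Pi(go,p),\qquad X=Z-Z^* .$$
Locally in $p$ the integrand has compact support, so $X$ is smooth.

**Proposition 3.1.** *There are absolute constants $m$ and $R_0$ such that, for $R\ge R_0$, the forms $X$ and $Y$ are skew-adjoint, have trace zero, and satisfy the following.*

1) *We have $\|Y\|\le C\delta$, and every component of $Z$ is an elementary integral of size at most $CR^{-1/2}$.*

2) *Every component of $d_AZ$ is a sum of a fixed number of elementary integrals of size at most $C\delta R^{-1/2}$.*

3) *We have $\|d_AY+E_B(X\wedge X)+F\|\le2^{-10}\delta$.*

*Proof.* Fix $p=g_0o$, and put $\omega=dA^p$. This is a closed form with $\omega=F^p+O(\delta^2)$, by Lemma 0.2. The quantities $T_s$ and $\mathcal N_s$ below refer to this $\omega$.

*The drift.* We have $\|Y\|\le C_m\delta$. Also $\tau(Y)=0$, since $\tau(A^q)=I_q\tau(F)=0$. By Lemma 0.2, as forms in $p$,
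$$d_A\big(\Pi A^q\Pi^*\big)=\Pi\,(dA^q+2A^q\wedge A^q)\,\Pi^*=F+O(\delta^2).$$
At our fixed point $p$,
$$\Pi(p,q)A^q(p)\Pi(q,p)=(I_qF^p)_p=(I_q\omega)_p+O(\delta^2).$$
The function $\kappa_m(d(p,q))$ and its derivative are integrable in $q$. Differentiating under the integral and applying Lemma 2.3, we get
$$d_AY(p)=\mathcal N^m\omega(p)-\nu_mF(p)+O(C_m\delta^2).\tag{3.1}$$

*The integrand at $p$.* Parametrize $g$ by $(k,x,t)$ as in (0.1), so that $g^{-1}p=(x,t)$. Write $\tilde\beta=\Pi(p,go)\,\beta_{g,\xi}(p)\,\Pi(go,p)$. Define skew-adjoint covectors $\Theta_j$ at $o$ by
$$(g_0k)_*\Theta_j=e^t\,\Pi(p,go)\,(g_*d\varphi_j)(p)\,\Pi(go,p),$$
and put $\Theta=\sum_j\Theta_j$. Then
$$e^t\tilde\beta=\eta(x)\,(g_0k)_*\big(R^{-4}\chi_1(t)\,e_1-\tfrac12\chi_2(t)\,\Theta\big).\tag{3.2}$$
In every quadratic expression, the factor $e^{-2t}$ coming from (3.2) cancels the density in (0.1). The product $\chi_2\Theta$ vanishes unless $t\in[2R^7,2R^7+3R^5]$, and $\chi_1=1$ on this interval.

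The covector $\Theta_j$ depends on $\xi$ only through $\xi_j$. It has three further properties:
$$\|\Theta_j\|\le C\delta,\qquad \Theta_j\wedge\Theta_j=0,\qquad\int\Theta_j\,d\xi_j=T_{t-j}(g_0k)+O(\delta^2).\tag{3.3}$$
The first two hold because at most one summand of $\varphi_j$ contributes at a given point. Thus $\Theta_j$ is a single element of $B$ times a bounded real covector.

For the third, Lemma 0.2 shows that conjugation by $\Pi(p,go)$ turns $z_{F^{go}}$ into $z_\omega+O(\delta^2)$. The variable $y=e^jx-l-\xi_j$ runs over $\mathbb R^2$ as $l$ and $\xi_j$ vary, and $gh_{j,l}=g_0k\,a_{j-t}\,n_{-y}$. Integration in $y$ gives the definition of $T_{t-j}$.

For $j\ne j'$, the variables $\xi_j,\xi_{j'}$ are independent and $|j-j'|\ge R$. By (3.3) and Corollary 2.2, the integral over $K\times\Xi$ of $f(k)\Theta_j^a\Theta_{j'}^{a'}$ is
$$O(e^{-R}\delta^2+\delta^3)=O(\delta^3),$$
when $f$ is $1$ or a matrix coefficient of $k$. There are $R^4$ diagonal terms and fewer than $R^8$ others. Hence, for all $x$ and $t$,
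$$\Big\|\iint\Theta^a\Theta^{a*}\,dk\,d\xi\Big\|\le CR^4\delta^2,\qquad\Big\|\iint k_*(\Theta\wedge\Theta)\,dk\,d\xi\Big\|\le CR^8\delta^3 .\tag{3.4}$$

*Proof of* 1). The bound $\|\Theta\|\le CR^4\delta=CR^{-3}$ gives
$$\iint\|\beta_{g,\xi}(p)\|^2\,dg\,d\xi\le C\,(R^{-8}R^7+R^5R^{-6})\le CR^{-1}.\tag{3.5}$$

*Proof of* 2). With $q=go$ and $\Pi=\Pi(\cdot,q)$, we have
$$d_AZ=\int\Pi\,d\beta\;d\mathbf c\;\Pi^*+\int\Pi\,A^q\wedge\beta\;d\mathbf c\;\Pi^*+\int\Pi\,\beta\;d\mathbf c\wedge A^q\,\Pi^* .$$
A skew-adjoint contraction $a$ equals $(u-u^*)/2$, for the unitary $u=a+(1+a^2)^{1/2}$. Apply this to the components of $A^q/\delta$ in the last term. By (3.5), the last two terms are then sums of elementary integrals of size at most $C\delta R^{-1/2}$.

In the first term,
$$d\beta=g_*\Big[R^{-4}\,d(\eta\chi_1)\wedge dx_1-\tfrac12\,d(\eta\chi_2)\wedge\sum_jd\varphi_j\Big].$$
On the relevant supports $|d\eta|\le Ce^{-R^7}$, so $|d(\eta\chi_1)|\le CR^{-7}$ and $|d(\eta\chi_2)|\le CR^{-5}$.

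If $u=\sum_a\lambda_a\Theta^a$ with scalar $\lambda_a$, then $uu^*\le(\sum|\lambda_a|^2)\sum\Theta^a\Theta^{a*}$. So (3.4) bounds the squared size of the first term by
$$C\big(R^{-8}R^{-14}R^7+R^{-10}\,R^4\delta^2\,R^5\big)\le C\delta^2R^{-1}.$$

*Proof of* 3). By (1.1), $E_B(Z^*\wedge Z)$ is scalar, and $E_B(Z\wedge Z^*)=-\mathcal D$, where $\mathcal D=-\iint\tilde\beta\wedge\tilde\beta^*\,dg\,d\xi$. Since $\tau(X\wedge X)=0$, it follows that
$$E_B(X\wedge X)=\mathcal D-\tau(\mathcal D).$$

By (3.2) and the skew-adjointness of $\Theta$,
$$e^{2t}\,\tilde\beta\wedge\tilde\beta^*=\eta^2\,(g_0k)_*\big(R^{-4}\chi_2\;e_1\wedge\Theta-\tfrac14\chi_2^2\;\Theta\wedge\Theta\big).$$
We integrate, using (3.3) and (3.4):
$$\mathcal D=-R^{-4}\sum_{j\in J}\int\chi_2(t)\,\mathcal N_{t-j}\omega(p)\,dt+O(R^5\delta^2)+O(R^{13}\delta^3).$$
For $R^5\ge m$, Corollary 2.2 shows that each of the $R^4$ integrals equals $\mathcal N^m\omega(p)+O(e^{-m}\delta)$. Together with (3.1), this shows that $\mathcal E=d_AY+\mathcal D+F$ satisfies
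$$\|\mathcal E\|\le\big(|1-\nu_m|+Ce^{-m}+CR^{-1}+C_m\delta\big)\,\delta .$$
By Lemma 2.4 we can fix $m$, and then $R_0$, so that $\|\mathcal E\|\le2^{-11}\delta$.

Finally, $\tau(F)=0$ and $\tau(d_AY)=d\tau(Y)=0$, so $\tau(\mathcal D)=\tau(\mathcal E)$. The form in 3) is therefore $\mathcal E-\tau(\mathcal E)$, of norm at most $2^{-10}\delta$. $\square$

## §4. Construction of a coboundary from a connection of small curvature

In this section $\Lambda\le G$ is any torsion-free discrete subgroup, with a cocycle action on $P$ and crossed product $\mathcal M$. We first check that the construction of Section 3 can be made equivariant.

**Lemma 4.1.** *Let $(U,A)$ be a $\Lambda$-connection with $\|F\|\le\delta$ and $\tau(F)=0$. There is a circular white noise $\mathbf c$ in $\tilde P$, free from $P$ and generating $\tilde P$ with it, for which $X$ and $Y$ are covariant.*

*Proof.* Let $\mathcal F\subset G$ be a locally finite Borel fundamental domain for $\Lambda$. Generate $N$ by a white noise $\mathbf c_0$ on $\mathcal F\times\Xi$. The conjugates $u_\gamma\mathbf c_0u_\gamma^*$, placed on the sets $\gamma\mathcal F\times\Xi$, form a white noise $\mathbf c'$ on $G\times\Xi$ which is free from $P$.

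Define $V(\gamma g)=U_\gamma(go)\,u_\gamma^*\in\mathcal U(P)$ for $g\in\mathcal F$, and put $d\mathbf c=V\,d\mathbf c'\,V^*$. The identity satisfied by the automorphy factor gives, for all $\gamma$ and $g$,
$$d\mathbf c(\gamma g,\xi)=U_\gamma(go)\,d\mathbf c(g,\xi)\,U_\gamma(go)^* .$$

By (0.3), the forms $\gamma^*A^{\gamma q}$ and $\gamma^*F^{\gamma q}$ are the conjugates of $A^q$ and $F^q$ by $U_\gamma(q)$. Hence
$$\gamma^*\beta_{\gamma g,\xi}=U_\gamma(go)\,\beta_{g,\xi}\,U_\gamma(go)^* .$$
Substituting $\gamma g$ for $g$ in $Z$, and $\gamma q$ for $q$ in $Y$, proves the lemma. $\square$

**Theorem 4.2.** *There is an absolute constant $\delta_0>0$ with the following property. If a cocycle action of $\Lambda$ admits a $\Lambda$-connection with $\|F\|\le\delta_0$ and $\tau(F)=0$, then its stabilization has a splitting over $\Lambda$.*

*Proof.* Let $R$ be large and $\delta=R^{-7}$. We first show that a $\Lambda$-connection $A_0$ with $\|F_0\|\le\delta/2$ and $\tau(F_0)=0$ can be replaced, after stabilization, by a $\Lambda$-connection $A'$ with the same automorphy factor and
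$$\|F'\|\le\tfrac12(2R)^{-7}=2^{-8}\delta,\qquad\tau(F')=0,\qquad\|A'-A_0\|\le CR^{-1/2}.\tag{4.1}$$

Let $n$ be a large integer and $\varepsilon=10/n$. As long as $\|F_k\|\le\delta$, stabilize once more, form $X_k$ and $Y_k$ from $A_k$ by Lemma 4.1, and put
$$A_{k+1}=A_k+\sqrt\varepsilon\,X_k+\varepsilon\,Y_k .$$
This is a $\Lambda$-connection, and $\tau(F_{k+1})=0$. Write $\mathbb E_k$ for the expectation onto the algebra $P$ as it stands before this step. By Proposition 3.1,
$$F_{k+1}=(1-\varepsilon)F_k+\varepsilon\,\mathcal R_k+\sqrt\varepsilon\;d_{A_k}X_k+\varepsilon\big(X_k\wedge X_k-\mathbb E_k(X_k\wedge X_k)\big)+O(\varepsilon^{3/2}),$$
where $\|\mathcal R_k\|\le2^{-10}\delta$.

Solve this linear recursion for $k\le n$, and evaluate a component at a point. By Lemma 1.1, the terms $\sqrt\varepsilon\,d_{A_l}X_l$ contribute at most $C\delta R^{-1/2}$. By Lemma 1.2, the centered quadratic terms contribute at most $C\varepsilon\sqrt n\le C\sqrt\varepsilon$. These bounds do not depend on the point, so
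$$\|F_k\|\le(1-\varepsilon)^k\,\frac\delta2+2^{-10}\delta+C\delta R^{-1/2}+C\sqrt\varepsilon .$$

For $R$ larger than an absolute constant, and $n$ large in terms of $R$, the last two terms add up to at most $2^{-10}\delta$. By induction $\|F_k\|\le\delta$ for all $k\le n$, so the process is defined up to time $n$. Since $e^{-10}<2^{-14}$, we get $\|F_n\|\le2^{-8}\delta$. Lemma 1.1 and Proposition 3.1 also give $\|A_n-A_0\|\le CR^{-1/2}$. This proves (4.1), with $A'=A_n$.

Fix an admissible $R$, put $\delta_0=R^{-7}/2$, and apply (4.1) successively with $R,2R,4R,\dots$. All the steps take place in a single stabilization. The connections obtained form a uniformly Cauchy sequence, and their curvatures tend to zero.

Their parallel transports therefore converge in norm to unitaries $\Pi(p,q)\in\tilde P$ satisfying (0.3). By Lemma 0.2, $\Pi(p,q)\Pi(q,q')=\Pi(p,q')$. Put
$$\pi(\gamma)=\Pi(o,\gamma o)\,U_\gamma(o)\in\mathcal U(\tilde P)\,u_\gamma .$$
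Then
$$\pi(\gamma)\pi(\gamma')=\Pi(o,\gamma o)\,\Pi(\gamma o,\gamma\gamma'o)\,U_\gamma(\gamma'o)\,U_{\gamma'}(o)=\pi(\gamma\gamma').\qquad\square$$

## §5. Connections of small curvature obtained from walls with wide collars

In this section we construct the connections to which Theorem 4.2 applies. We use two published facts about a torsion-free lattice $\Gamma_0\le G$.

- Any two distinct points at infinity are separated by the limit circle of a closed orientable quasi-Fuchsian surface subgroup of $\Gamma_0$. This is due to Kahn and Markovic [KM] for cocompact lattices (see [BW]), and to Cooper and Futer [CF, Theorem 1.1] otherwise.
- Geometrically finite subgroups of $\Gamma_0$ are separable, by Agol [Ag] and Wise [Wi].

The *wall* of a closed orientable quasi-Fuchsian surface group $\Sigma$ is the convex hull $\mathcal C$ of its limit circle, with one of its two sides chosen as positive. The group $\Sigma$ acts on $\mathcal C$ freely and cocompactly, and preserves the sides. Let $s_{\mathcal C}$ be the signed distance to $\mathcal C$. For $D>0$, the *shell* of the wall is $\{D<s_{\mathcal C}<D+3\}$, and its *core* is $\{D+1\le s_{\mathcal C}\le D+2\}$.

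Consider a family of walls at mutual distances greater than $2D+6$. Two points outside all the cores belong to the same *region* if they lie on the same side of every core. The regions are open. The $(D+3)$-neighborhood of a wall is connected and misses the other shells. Hence each of the two parts of a shell outside its core lies in a single region.

**Lemma 5.1.** *There are closed orientable quasi-Fuchsian surface subgroups $\Sigma_1,\dots,\Sigma_r$ of $\Gamma_0$ with the following property. For every $D$, there are a finite-index subgroup $\Gamma_1\le\Gamma_0$ and finitely many $\Gamma_1$-invariant families of walls $\mathcal W_1,\dots,\mathcal W_k$ such that:*

1) *distinct walls in the same family are at distance greater than $2D+6$;*

2) *each wall is the wall of a conjugate $\Sigma$ of some $\Sigma_i$, and its stabilizer in $\Gamma_1$ is contained in $\Sigma$;*

3) *a subgroup of $\Gamma_1$ that preserves a region of every family is abelian.*

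*Proof.* No geodesic line is contained in a horoball. So there is a compact subset of $\mathbb H$ that meets some $\Gamma_0$-translate of every line. The pairs of endpoints of the lines meeting it form a compact set, and being separated by a given circle is an open condition.

As in [BW], we can therefore choose $\Sigma_1,\dots,\Sigma_r$ so that any two distinct points at infinity are separated by a $\Gamma_0$-translate of one of their limit circles. Let $\mathcal C_i$ be the wall of $\Sigma_i$.

By cocompactness, the elements $\gamma\in\Gamma_0$ with $d(\gamma\mathcal C_i,\mathcal C_i)\le2D+6$ form finitely many double cosets of $\Sigma_i$. By separability, some finite-index subgroup containing $\Sigma_i$ avoids all of these except $\Sigma_i$ itself. Let $\Gamma_1$ be a finite-index normal subgroup contained in these $r$ subgroups. The finitely many families $\gamma_0\Gamma_1\mathcal C_i$, for $\gamma_0\in\Gamma_0$, satisfy 1) and 2).

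If $\gamma$ is loxodromic, its fixed points are separated by the limit circle of a wall $\mathcal C$ in one of the families. For any $p$, the numbers $s_{\mathcal C}(\gamma^np)$ tend to opposite infinities as $n\to\pm\infty$. So $\gamma$ preserves no region of that family. A torsion-free discrete group without loxodromic elements is abelian, which proves 3). $\square$

The next lemma uses the exponential growth of the collar of a wall. It is essential that its constants do not depend on the splittings or on the subgroup.

**Lemma 5.2.** *For each $\Sigma$ as above there are constants $C_\Sigma$ and $D_\Sigma$ with the following property. Let $\pi_-,\pi_+$ be two splittings over a subgroup $\Lambda'\le\Sigma$, for a cocycle action on a $\mathrm{II}_1$ factor $P$. If $D\ge D_\Sigma$, there is a smooth $\mathcal U(P)$-valued function $W$ on the shell with*
$$W(\gamma p)=\pi_+(\gamma)\,W(p)\,\pi_-(\gamma)^*\quad(\gamma\in\Lambda'),\qquad\|dW\|\le C_\Sigma e^{-D},\qquad\tau(W^*dW)=0 .$$

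*Proof.* Let $\Sigma$ act freely and cocompactly on the hyperbolic plane $\mathbb H^2$, and fix an invariant geodesic triangulation. We first define a function $W_0$ on $\mathbb H^2$ with the stated equivariance, one $\Lambda'$-orbit of simplices at a time. On representative vertices put $W_0=1$.

Every unitary of $P$ is $e^{iH}$ for some self-adjoint $H$ with $\|H\|\le3\pi$ and $\tau(H)=0$. Indeed, one may correct the principal logarithm by $\pm2\pi$ times a commuting projection of suitable trace. On each representative edge, join the two endpoint values by a path $W_0(x)e^{isH}$ with such an $H$.

The boundary of each triangle now carries a loop of winding number zero, with Lipschitz constant bounded in terms of $\Sigma$. By Lemma A1 of the appendix, $W_0$ extends over the triangles with a Lipschitz constant depending only on $\Sigma$.

For unitaries $x,y$ near $1$ we have $\tau(\log xy)=\tau(\log x)+\tau(\log y)$. So there is a real function $\vartheta_0$ on $\mathbb H^2$ whose local increments are $-i\,\tau\big(\log W_0(x)^*W_0(x')\big)$. It is constant on the 1-skeleton, and its increments are invariant. Hence it is $\Lambda'$-invariant.

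Choose a $\Sigma$-equivariant Lipschitz map $\mathcal C\to\mathbb H^2$; one exists by cocompactness and contractibility. Let $\mathrm{pr}$ be its composition with the nearest point retraction $\mathbb H\to\mathcal C$. At distance at least $s$ from $\mathcal C$, this retraction is locally $(1/\cosh s)$-Lipschitz. So $W_1=W_0\circ\mathrm{pr}$ has Lipschitz constant at most $C_\Sigma e^{-D}$ on every unit ball centered in the shell.

Convolve $W_1$ with a smooth radial probability density supported in the unit ball. For $D$ large the result is close to $W_1$, and hence invertible. Let $W$ be its unitary polar part. It is smooth and equivariant, and $\|dW\|\le C_\Sigma e^{-D}$ after enlarging the constant.

The invariant function $\vartheta=\vartheta_0\circ\mathrm{pr}-i\,\tau(\log W_1^*W)$ satisfies $i\,d\vartheta=\tau(W^*dW)$. Replace $W$ by $e^{-i\vartheta}W$. $\square$

We now fix $D$, large in terms of $\Sigma_1,\dots,\Sigma_r$ and $\delta_0$. We then fix $\Gamma_1$ and the families given by Lemma 5.1.

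**Proposition 5.3.** *Let $\Lambda\le\Gamma_1$, and let $\mathcal W$ be one of the families. If the stabilizer in $\Lambda$ of every region of $\mathcal W$ is stably split, then $\Lambda$ is stably split.*

*Proof.* Take a cocycle action of $\Lambda$. There are countably many regions, and the stabilization of the action of a subgroup sits inside the stabilization of the whole action. So, after stabilizing, we may assume that $P$ is a $\mathrm{II}_1$ factor and that there is a splitting over the stabilizer of one region in each $\Lambda$-orbit.

These splittings define a flat $\mathcal G$-bundle over the complement of the images of the cores in $\Lambda\backslash\mathbb H$. We extend it across each core.

Let $\Lambda'$ be the stabilizer in $\Lambda$ of a wall $\mathcal C$. Over the inner and outer parts of its shell, the flat bundle is given by two splittings $\pi_-$ and $\pi_+$ over $\Lambda'$. Take $W$ from Lemma 5.2, and put $\theta=W^*dW$.

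Let $\chi$ be a smooth $\Lambda'$-invariant function with $0\le\chi\le1$ and $|d\chi|\le C$, equal to $0$ for $s_{\mathcal C}\le D+1$ and to $1$ for $s_{\mathcal C}\ge D+2$. Such a function is obtained by smoothing a function of $s_{\mathcal C}$. Over the shell, use the bundle defined by $\pi_-$, with the connection
$$A=\chi\,\theta .$$
On the inner part this is the given flat bundle. On the outer part, multiplication by $W$ identifies it with the flat bundle defined by $\pi_+$.

Gluing along all the shells gives a $\Lambda$-connection. Its curvature vanishes outside the cores, and in a core it is
$$F=d\chi\wedge\theta+(\chi^2-\chi)\,\theta\wedge\theta .$$
Thus $\tau(F)=0$. Since $\|\theta\|\le\max_iC_{\Sigma_i}e^{-D}$, our choice of $D$ gives $\|F\|\le\delta_0$. Theorem 4.2 now applies. $\square$

## §6. The vanishing theorem and the embeddings into free group factors

In this section we assemble the results. Finite-index subgroups were needed to obtain wide collars, and the following lemma lets us return to the original group.

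**Lemma 6.1.** *If a finite-index subgroup $\Lambda'\le\Lambda$ is stably split, then so is $\Lambda$.*

*Proof.* After stabilizing, assume that $P$ is a $\mathrm{II}_1$ factor. Choose a partition of unity $(p_q)_{q\in\Lambda/\Lambda'}$ by projections of equal trace. Multiplying each $u_\gamma$ by a unitary of $P$, we may assume that $u_\gamma p_qu_\gamma^*=p_{\gamma q}$.

Let $p$ be the projection of the trivial coset. Then $pPp$ and the elements $pu_\gamma$, $\gamma\in\Lambda'$, generate the crossed product of a cocycle action of $\Lambda'$.

The compressions by $p$ of free semicircular generators of $N$ form a free semicircular system, free from $p\mathcal Mp$. So the stabilization of this action lies in $p(\mathcal M*N)p$. We obtain a homomorphism $\pi'$ on $\Lambda'$ with $\pi'(\gamma)\in\mathcal U(p\tilde Pp)\,u_\gamma$.

If $s(q)$ are coset representatives, the induced representation
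$$\pi(\gamma)=\sum_qu_{s(\gamma q)}\;\pi'\big(s(\gamma q)^{-1}\gamma\,s(q)\big)\;u_{s(q)}^*$$
is a splitting over $\Lambda$. $\square$

We can now state the main result.

**Theorem 6.2.** *Let $\Gamma$ be a subgroup of a lattice in $\mathrm{PSL}(2,\mathbb C)$.*

1) *For every cocycle action $(\alpha,v)$ of $\Gamma$ on a tracial von Neumann algebra $P$, the cocycle $v$ is a coboundary in the stabilization. That is, there are unitaries $x_\gamma\in\tilde P$ with*
$$x_\gamma\,\alpha_\gamma(x_{\gamma'})\,v(\gamma,\gamma')=x_{\gamma\gamma'}\qquad(\gamma,\gamma'\in\Gamma).$$

2) *For every $\sigma\in Z^2(\Gamma,\mathbb T)$, there is a trace-preserving embedding of $L(\Gamma,\sigma)$ into $L(\mathbb F_2)$.*

*Proof.* 1) By Selberg's lemma, the lattice has a torsion-free subgroup $\Gamma_0$ of finite index. Take $\Gamma_1$ and $\mathcal W_1,\dots,\mathcal W_k$ as in Section 5. Say that $\Lambda\le\Gamma_1$ has *level* $j$ if it preserves a region of each of $\mathcal W_1,\dots,\mathcal W_j$.

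Groups of level $k$ are abelian by Lemma 5.1, and so they are stably split by Popa's theorem. If $\Lambda$ has level $j<k$, the stabilizers in $\Lambda$ of the regions of $\mathcal W_{j+1}$ have level $j+1$. By Proposition 5.3 and downward induction, all groups of level $0$ are stably split.

These are all the subgroups of $\Gamma_1$. Lemma 6.1, applied to $\Gamma\cap\Gamma_1\le\Gamma$, finishes the proof of 1).

2) We follow the argument of [CJ] and [Po2]. Write $\Gamma=\mathbb F_\infty/H$. Then $L(\mathbb F_\infty)=L(H)\rtimes\Gamma$ for a cocycle action $(\alpha,v)$.

We may assume that $\sigma$ is normalized. The cocycle actions $(\alpha,v)$ and $(\alpha,\bar\sigma v)$ give the same algebra $\tilde P$ and the same automorphisms of it, since these depend only on $\alpha$ and $\mathrm{Ad}\,v$. Apply 1) to $(\alpha,\bar\sigma v)$. The unitaries
$$\pi(\gamma)=x_\gamma u_\gamma\in L(\mathbb F_\infty)*N$$
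satisfy $\pi(\gamma)\pi(\gamma')=\sigma(\gamma,\gamma')\,\pi(\gamma\gamma')$, and $\tau(\pi(\gamma))=0$ for $\gamma\ne e$. They therefore generate a copy of $L(\Gamma,\sigma)$.

Finally, $L(\mathbb F_\infty)*N\cong L(\mathbb F_\infty)\subset L(\mathbb F_2)$. $\square$

The Peterson–Thom theorem, due to Hayes [Ha] together with Belinschi–Capitaine [BC] and Bordenave–Collins [BoC], says that two amenable subalgebras of $L(\mathbb F_2)$ with diffuse intersection generate an amenable algebra. This property passes to subalgebras. We obtain in particular the case of closed hyperbolic 3-manifold groups in [ACFI, Conjecture 5.7].

**Corollary 6.3.** *For $\Gamma$ and $\sigma$ as in Theorem 6.2, any two amenable von Neumann subalgebras of $L(\Gamma,\sigma)$ with diffuse intersection generate an amenable algebra.*

**Corollary 6.4.** *Let $\Gamma$ and $\Lambda$ be lattices in $\mathrm{PSL}(2,\mathbb C)$, and let $t>0$. Then $L(\Gamma)$ embeds unitally into the amplification $L(\Lambda)^t$.*

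*Proof.* The lattice $\Lambda$ contains $\mathbb F_\infty$, and $L(\mathbb F_\infty)^t\cong L(\mathbb F_\infty)$ by [Ra2]. So $L(\Gamma)\hookrightarrow L(\mathbb F_\infty)^t\subset L(\Lambda)^t$. $\square$

*Remark.* The works [Ha, BC, BoC] also show that nonamenable subfactors of $L(\mathbb F_2)$ have positive 1-bounded entropy. For a lattice $\Gamma$, this entropy is finite by [Sh2]. By [HJK, Corollary 1.4], $L(\Gamma)^t$ is then not isomorphic to $L(\Gamma)$ for any $t\ne1$, although each embeds into the other.

## Appendix

### Uniform filling of loops of unitaries

In this appendix we prove the extension property used in Lemma 5.2. The *winding number* of a piecewise smooth loop $W$ of unitaries is $\frac1{2\pi i}\oint\tau(W^*dW)$.

Handelman [Han], extending [ASS], proved that $\pi_1(\mathcal U(\mathcal P))\cong K_0(\mathcal P)$ in the norm topology, for every von Neumann algebra $\mathcal P$ of type $\mathrm{II}_1$. Thus a loop is null-homotopic when its winding number, computed with the center-valued trace, is zero.

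**Lemma A1.** *For every $L$ there is $L'$ with the following property. If $P$ is a $\mathrm{II}_1$ factor, every piecewise smooth $L$-Lipschitz loop in $\mathcal U(P)$ with winding number zero extends to an $L'$-Lipschitz map from the disc to $\mathcal U(P)$.*

*Proof.* Otherwise there are such loops $W_i$, in factors $P_i$, where $W_i$ has no $i$-Lipschitz extension. Together they form a Lipschitz loop in the unitary group of the type $\mathrm{II}_1$ algebra $\mathcal P=\prod_iP_i$.

Its class in $K_0(\mathcal P)$ is determined by the center-valued trace, whose coordinates are the winding numbers of the $W_i$. So the class is zero, and the loop extends continuously to the disc.

Approximate this extension uniformly by a Lipschitz map into $\mathcal P$ with the same boundary values, and take unitary polar parts. The coordinates of the result extend the $W_i$ with a common Lipschitz constant. This is a contradiction. $\square$

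## REFERENCES

[Ag] I. Agol, *The virtual Haken conjecture*, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. **18** (2013), 1045–1087.

[ASS] H. Araki, M.-S. B. Smith, L. Smith, *On the homotopical significance of the type of von Neumann algebra factors*, Comm. Math. Phys. **22** (1971), 71–88.

[ACFI] J. F. Ariza Mejia, I. Chifan, A. Fernandez Quero, A. Ioana, *Amenable absorption in von Neumann algebras of hyperbolic groups*, arXiv:2606.10105.

[BC] S. Belinschi, M. Capitaine, *Strong convergence of tensor products of independent G.U.E. matrices*, arXiv:2205.07695.

[BW] N. Bergeron, D. T. Wise, *A boundary criterion for cubulation*, Amer. J. Math. **134** (2012), 843–859.

[BS] P. Biane, R. Speicher, *Stochastic calculus with respect to free Brownian motion and analysis on Wigner space*, Probab. Theory Related Fields **112** (1998), 373–409.

[BoC] C. Bordenave, B. Collins, *Norm of matrix-valued polynomials in random unitaries and permutations*, arXiv:2304.05714.

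[BL] J.-P. Bourguignon, H. B. Lawson, *Stability and isolation phenomena for Yang–Mills fields*, Comm. Math. Phys. **79** (1981), 189–230.

[CJ] A. Connes, V. F. R. Jones, *Property T for von Neumann algebras*, Bull. London Math. Soc. **17** (1985), 57–62.

[CF] D. Cooper, D. Futer, *Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic 3-manifolds*, Geom. Topol. **23** (2019), 241–298.

[Ga] D. Gaboriau, *Invariants $\ell^2$ de relations d'équivalence et de groupes*, Publ. Math. IHÉS **95** (2002), 93–150.

[Gr] M. Gromov, *Positive curvature, macroscopic dimension, spectral gaps and higher signatures*, in Functional Analysis on the Eve of the 21st Century II, Progr. Math. **132**, Birkhäuser, 1996, 1–213.

[Han] D. Handelman, *$K_0$ of von Neumann algebras and AF $C^*$-algebras*, Quart. J. Math. Oxford **29** (1978), 427–441.

[Ha] B. Hayes, *A random matrix approach to the Peterson–Thom conjecture*, Indiana Univ. Math. J. **71** (2022), 1243–1297.

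[HJK] B. Hayes, D. Jekel, S. Kunnawalkam Elayavalli, *Property (T) and strong 1-boundedness for von Neumann algebras*, arXiv:2107.03278.

[KM] J. Kahn, V. Markovic, *Immersing almost geodesic surfaces in a closed hyperbolic three manifold*, Ann. of Math. **175** (2012), 1127–1190.

[Na] J. Nash, *$C^1$ isometric imbeddings*, Ann. of Math. **60** (1954), 383–396.

[OAI] OpenAI, *An isomorphism of the free group factors*, preprint, September 2026.

[Po1] S. Popa, *Orthogonal pairs of $*$-subalgebras in finite von Neumann algebras*, J. Operator Theory **9** (1983), 253–268.

[Po2] S. Popa, *On the vanishing cohomology problem for cocycle actions of groups on $\mathrm{II}_1$ factors*, Ann. Sci. Éc. Norm. Supér. **54** (2021), 407–443.

[Ra1] F. Rădulescu, *Non-commutative Markov processes in free group factors, related to Berezin's quantization and automorphic forms*, arXiv preprint, December 1999.

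[Ra2] F. Rădulescu, *The fundamental group of the von Neumann algebra of a free group with infinitely many generators is $\mathbb R_+\setminus\{0\}$*, J. Amer. Math. Soc. **5** (1992), 517–532.

[Sh1] D. Shlyakhtenko, *$A$-valued semicircular systems*, J. Funct. Anal. **166** (1999), 1–47.

[Sh2] D. Shlyakhtenko, *Von Neumann algebras of sofic groups with $\beta_1^{(2)}=0$ are strongly 1-bounded*, J. Operator Theory **85** (2021), 217–228.

[Sh3] D. Shlyakhtenko, *On the $\mathrm{II}_1$ factors of Fuchsian groups*, arXiv:2609.11074.

[Sh4] D. Shlyakhtenko, *On the isomorphism of semicircular algebras*, arXiv:2610.19590.

[Wi] D. T. Wise, *The structure of groups with a quasiconvex hierarchy*, Ann. of Math. Studies **209**, Princeton University Press, 2021.
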